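\documentclass[final]{siamltex}
\usepackage{amsfonts,amsmath,enumerate,hyperref}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\BP}{\mathsf{B}}
\newcommand{\sech}{\operatorname{sech}}
\newtheorem{remark}[theorem]{Remark}

\title{The Reconstruction Threshold for Colorings on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take a random $k$-coloring of a tree with branching factor $\Delta$ and reveal the colors at depth $\ell$. For which $\Delta$ do they retain information about the root as $\ell\to\infty$? The threshold was known to have the form $k(\ln k+\ln\ln k+\gamma_k)$, with $\gamma_k$ between $1-\ln 2-o(1)$ and an unspecified constant less than $1$.

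We prove that
\[
\gamma_k=\gamma_*-(\ln\ln k)^{-2+o(1)},
\]
both on the complete tree and on the Poisson Galton--Watson tree. The constant $\gamma_*$ is an explicit average over the unique solution of a distributional equation that does not involve $k$, and $0.828<\gamma_*<0.889$. The convergence of $\gamma_k$ to $\gamma_*$ confirms a prediction of Budzynski and Semerjian, whose numerical estimate is $\gamma_*\approx0.871$. The negative fourth term appears to be new. Below the threshold the bias at the root decays exponentially with the depth, and on the complete tree it follows that the Glauber dynamics mixes in $O(N\log N)$ steps.
\end{abstract}

\begin{keywords}
Reconstruction, Random colorings, Extremality of Gibbs measure, Clustering threshold
\end{keywords}

\begin{AMS}
60K35, 60J80
\end{AMS}

\pagestyle{myheadings}
\thispagestyle{plain}

\section{Introduction}

The reconstruction problem asks how much a random configuration on a tree, observed far from the root, says about the root. The answer decides whether the free-boundary Gibbs measure is extremal, and it governs the mixing time of the Glauber dynamics on the tree \cite{BKMP,SZ17}. For colorings it is also the conjectured location of the clustering transition on sparse random graphs \cite{KMRSZ}.

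We treat two trees at once: the complete tree in which each vertex has $\Delta$ children, and the Galton--Watson tree with Poisson$(\Delta)$ offspring. Let $T_\ell$ be the tree down to depth $\ell$, let $L_\ell$ be its vertices at depth $\ell$, and let $\mu_\ell$ be the uniform measure on the proper $k$-colorings of $T_\ell$. For $\tau\sim\mu_\ell$ and $c\in[k]$ put
\[
X_\ell(c)=\mu_\ell\big(\sigma(\mathrm{root})=c\,\big|\,\sigma(L_\ell)=\tau(L_\ell)\big).
\]
Expectations are over $\tau$, and also over the tree when it is random.

\begin{definition}
{\em Reconstruction} holds if $\lim_{\ell\to\infty}\E|X_\ell(c)-1/k|>0$. Otherwise {\em non-reconstruction} holds.
\end{definition}

Bhatnagar, Vera, Vigoda and Weitz \cite{BVVW} proved non-reconstruction, with exponential decay, for $k>C\Delta/\ln\Delta$ with $C>1$ and $\Delta$ large. This matches to first order the reconstruction bound of Mossel and Peres \cite{MP}. Finer results are stated on the scale
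\begin{equation}\label{eq:scale}
\Delta=k(\ln k+\ln\ln k+\gamma),\qquad k\to\infty .
\end{equation}
For $\gamma>1$ the leaves determine the root with positive probability \cite{Semerjian,Sly}. Sly \cite{Sly} proved non-reconstruction for $\gamma<1-\ln2\approx0.307$; see \cite{Efth} for general Galton--Watson trees. Sly and Zhang \cite{SZ16} proved reconstruction for $\gamma\ge\beta$, where $\beta<1$ is not explicit. To our knowledge these are the best rigorous bounds for colorings. Budzynski and Semerjian \cite{BS} derived heuristically a limiting recursion for large $k$. They predicted that the threshold is at its critical value, which they estimated as $\gamma\approx0.871$.

We prove this prediction and find the size of the next term. To describe the constant, define for $h\in\reals$
\[
a(h)=\ln(1+e^h),\qquad w(h)=\sqrt{1+e^{-h}},\qquad \kappa(h)=\frac{2}{1+\sqrt{1+\sech(h/2)}} .
\]

\begin{theorem}\label{th:constant}
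There is exactly one law of a real random variable $H$ such that
\begin{equation}\label{eq:rde}
\E\, e^{i\omega H}=\exp\Big(-2\,\E\big[w(H)\big(1-\cos(\omega a(H))\big)\big]\Big)\qquad\text{for all }\omega\in\reals .
\end{equation}
The constant $\gamma_*:=\E\,\kappa(H)$ satisfies $0.828<\gamma_*<0.889$.
\end{theorem}

The next two theorems are the main results. Each holds for both trees.

\begin{theorem}\label{th:non}
There are constants $C$ and $k_0$ such that for $k\ge k_0$ and
\[
\Delta\le k\Big(\ln k+\ln\ln k+\gamma_*-\frac{C(\ln\ln\ln k)^5}{(\ln\ln k)^2}\Big),
\]
non-reconstruction holds. Moreover $\E|X_\ell(c)-1/k|\le k^{-\ell/3}$ for all $\ell\ge\ell_0(k)$.
\end{theorem}

\begin{theorem}\label{th:rec}
There are constants $\alpha>0$ and $k_0$ such that for $k\ge k_0$ and
\[
\Delta\ge k\Big(\ln k+\ln\ln k+\gamma_*-\frac{\alpha}{(\ln\ln k)^2}\Big),
\]
reconstruction holds. Moreover, for every $\ell$, the laws of $(T_\ell,\sigma(L_\ell))$ given two different colors at the root are at total variation distance at least $1-1/k$.
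\end{theorem}

The threshold is therefore $k\big(\ln k+\ln\ln k+\gamma_*-(\ln\ln k)^{-2+o(1)}\big)$. In particular, for fixed $\gamma$ in (\ref{eq:scale}) and large $k$, reconstruction holds if and only if $\gamma\ge\gamma_*$.

\begin{remark}[Relation to Earlier Work]
{\rm The recursion $\cR_\theta$ of Section~\ref{sec:limit}, including the reweighting by the square root of the likelihood ratio, is that of \cite{BS} in different notation. That paper also derives the lower bound $0.812$ on its critical value.

The closest rigorous work is by Wang, Yin, Yu and Zhang \cite{WYYZ}, who recently located the reconstruction threshold of random $k$-SAT at $\frac{2^k}{k}(\ln k+\ln\ln k+\gamma_*+o(1))$. They prove non-reconstruction at distance $(\ln\ln k)^{-1/16}$ below $\gamma_*$ and reconstruction at any fixed distance above it. They also prove that the limiting recursion has a sharp transition, so we claim no priority for that part of Section~\ref{sec:limit}. We use none of their results.

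What is new here is the passage between colorings and the limiting recursion, in both directions, and the two-sided analysis of the recursion with a cutoff, which gives the exponent $2$. Comparison of channels \cite{Blackwell} was used for colorings in \cite{SZ16}, and our final contraction step is a variant of the second moment argument in \cite{Sly}. Corrections that are inverse quadratic in a cutoff length, and the sine test function used to detect them, are familiar from the work of Brunet and Derrida on traveling fronts \cite{BD}.}
\end{remark}

The concentration and mixing theorems of \cite{BVVW} now extend up to the threshold. Sly and Zhang \cite{SZ17} proved two facts about colorings of the complete tree. First, non-reconstruction together with $\Delta<(k-1)^2$ implies the tail bound below. Second, for large $k$, non-reconstruction implies $O(N\log N)$ mixing time for the single-site Glauber dynamics on the tree with $N$ vertices and free boundary. Theorem~\ref{th:non} thus has the following consequence.

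\begin{corollary}
On the complete tree, in the range of Theorem~\ref{th:non}, there is $\xi=\xi(k,\Delta)>0$ such that for all large $\ell$,
\[
\Prob\Big[\max_c|kX_\ell(c)-1|\ge e^{-\xi\ell}\Big]\le\exp(-e^{\xi\ell}),
\]
and the Glauber dynamics has mixing time $O(N\log N)$.
\end{corollary}

We do not close the factor $(\ln\ln\ln k)^5$ between Theorems \ref{th:non} and \ref{th:rec}, and we do not certify the numerical value $0.871$.

Lastly, for large $k$ and average degree below the condensation threshold $(2+o(1))k\ln k$, reconstruction on the Erd\H{o}s--R\'enyi graph is equivalent to reconstruction on the Poisson tree \cite{CEJ}. So the same expansion gives the reconstruction threshold for colorings of sparse random graphs.

\section{Outline of the proof and of the paper}

Near the threshold the posterior at a vertex is almost always concentrated on the true color. The exceptions typically involve a single competing color. We therefore record the law of the log-likelihood ratio between two colors, as a finite measure on $\reals$.

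Section~\ref{sec:limit} studies the limiting recursion for such measures. It is monotone for a natural order, and at the critical parameter its fixed point has mass exactly $1$ and tails of order $1/t$.

Section~\ref{sec:rec} proves Theorem~\ref{th:rec}. An exact identity and a union bound over the competing colors show that the true process is no noisier than the limiting recursion with a cutoff. The cutoff sits at log-likelihood ratios of order $R\approx\ln\ln k$. It removes mass of order $1/R$ from the critical fixed point, and this gains $1/R^2$ in the threshold.

Section~\ref{sec:non} proves Theorem~\ref{th:non}. We give the observer extra information, so that every posterior is supported on two colors. The union bound is then nearly tight in a window of width $R/\ln R$. We show that slightly beyond the critical parameter the recursion has no approximate supersolution in such a window, which forces the noise to grow until a contraction takes over. Some computations are postponed to Section~\ref{sec:left}.

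Constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ are absolute.

\section{The limiting recursion}\label{sec:limit}

\subsection{Potentials}
Let $\cM$ be the set of finite positive measures on $\reals$ that are symmetric about $0$. Write $|\rho|$ for the mass of $\rho\in\cM$ and $\hat\rho$ for its Fourier transform. Let $g(x)=e^{-|x|/2}$. The {\em potential} of $\rho$ is $u_\rho=g*\rho$. It satisfies
\begin{equation}\label{eq:pot}
\hat u_\rho(\omega)=\frac{\hat\rho(\omega)}{\frac14+\omega^2},\qquad \int u_\rho=4|\rho|,\qquad u_\rho\le|\rho|,\qquad u_\rho(x')\ge g(x'-x)u_\rho(x).
\end{equation}
We also use the concave function
\[
G_\rho(t)=\int\min(e^{-h/2},te^{h/2})\,\rho(dh)=\sqrt t\,u_\rho(\ln t).
\]
Write $\rho\preceq\rho'$ if $u_\rho\le u_{\rho'}$. In that case (\ref{eq:pot}) gives
\begin{equation}\label{eq:close}
|\hat\rho'(\omega)-\hat\rho(\omega)|\le(1+4\omega^2)(|\rho'|-|\rho|).
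\end{equation}
So an increasing sequence of bounded mass converges weakly to an element of $\cM$, and the potentials converge pointwise and in $L^1$. An even, continuous, integrable function $u$ is a potential exactly when $u/4-u''\ge0$, that is, when $\sqrt t\,u(\ln t)$ is concave. Hence $\min(u_\rho,u_{\rho'})$ is the potential of a measure, which we call $\rho\wedge\rho'$.

Call an even, bounded, continuous, integrable function $v$ {\em admissible} if
\[
(\tfrac14+\omega^2)\hat v(\omega)=s-\int(1-\cos\omega x)\,\Pi(dx)
\]
for some $s\in\reals$ and some L\'evy measure $\Pi$. Then $\exp((\frac14+\omega^2)\hat v(\omega))$ is the Fourier transform of a measure $\cE(v)\in\cM$, of mass $\exp(\frac14\int v)$. The admissible functions form a convex cone. We have $\cE(0)=\delta_0$ and $\cE(v+sg)=e^s\cE(v)$ for all real $s$.

\begin{lemma}\label{lem:compare}
For admissible $v,v'$,
\[
u_{\cE(v')}-u_{\cE(v)}=\bar\rho*(v'-v),\qquad\text{where}\quad\bar\rho=\int_0^1\cE\big((1-s)v+sv'\big)\,ds .
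\]
Here $|\bar\rho|\le\max(|\cE(v)|,|\cE(v')|)$. If $v\le v'$, then $\cE(v)\preceq\bar\rho\preceq\cE(v')$.
\end{lemma}
\begin{proof}
Take Fourier transforms and use $e^{z'}-e^z=(z'-z)\int_0^1e^{(1-s)z+sz'}ds$. The identity shows that $\cE$ is monotone, and the other claims follow.
\end{proof}

For even $u$ define
\[
\cA u(x)=\sqrt{1-e^{-|x|}}\;u\big(\ln(e^{|x|}-1)\big),\qquad\text{so that}\qquad \cA u_\rho(x)=g(x)\,G_\rho(e^{|x|}-1).
\]
The substitution $|x|=a(h)$ shows that, for bounded even $\psi$,
\begin{equation}\label{eq:adjoint}
\int\psi\,\cA u=\int u\,\cA^*\psi,\qquad \cA^*\psi(x)=\sum_\pm w(\pm x)^{-3}\,\psi(a(\pm x)).
\end{equation}
Since $w(x)^{-2}+w(-x)^{-2}=1$, the function $\chi=\cA^*1$ takes values in $[2^{-1/2},1)$. For $\theta>0$ the limiting recursion is the map $\cR_\theta\rho=\theta\,\cE(\cA u_\rho)$.

\begin{lemma}\label{lem:formula}
For $\rho\in\cM$ the function $\cA u_\rho$ is admissible, and
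\begin{equation}\label{eq:R}
\widehat{\cR_\theta\rho}(\omega)=\theta\exp\Big(\int\kappa\,d\rho-2\int w(h)\big(1-\cos(\omega a(h))\big)\rho(dh)\Big).
\end{equation}
\end{lemma}
\begin{proof}
Let $A_h=w(h)(\delta_{a(h)}+\delta_{-a(h)})-2e^{-h/2}\delta_0$. Since $w(h)=e^{(a(h)-h)/2}$, for $x\ge0$ we have
\[
(g*A_h)(x)=g(x)e^{-h/2}\big(\min(e^x,e^{a(h)})-1\big)=g(x)\min\big(e^{h/2},(e^x-1)e^{-h/2}\big).
\]
The function $g*A_h$ is thus nonnegative, and its integral is $8(w(h)-e^{-h/2})\le8$. Integrating over $h$ against the symmetric measure $\rho$ gives $\cA u_\rho$. Hence
\[
(\tfrac14+\omega^2)\widehat{\cA u_\rho}(\omega)=\int\big(2w(h)\cos(\omega a(h))-2e^{-h/2}\big)\rho(dh).
\]
With $q=2\cosh(h/2)$, the even part of $2w(h)-2e^{-h/2}$ is $\sqrt{q^2+2q}-q=\kappa(h)$.
\end{proof}

By Lemma~\ref{lem:compare} and (\ref{eq:adjoint}), $\cR_\theta$ is monotone and
\begin{equation}\label{eq:lip}
\|u_{\cR_\theta\rho}-u_{\cR_\theta\rho'}\|_1\le\max(|\cR_\theta\rho|,|\cR_\theta\rho'|)\int\chi\,|u_\rho-u_{\rho'}| .
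\end{equation}
Define
\[
F(\rho)=\tfrac14\int(1-\chi)u_\rho,\qquad
\Psi_\rho(\omega)=\int\Big[\sum_\pm w(\pm h)\big(1-\cos(\omega a(\pm h))\big)-(1-\cos\omega h)\Big]\rho(dh).
\]
Then $F$ is monotone, and
\begin{equation}\label{eq:mass}
|\cR_\theta\rho|=\theta e^{|\rho|-F(\rho)},\qquad
\ln\frac{\widehat{\cR_\theta\rho}(\omega)}{|\cR_\theta\rho|}=\hat\rho(\omega)-|\rho|-\Psi_\rho(\omega).
\end{equation}
The following estimates are proved in Section~\ref{sec:left}.

\begin{lemma}\label{lem:elem}
Let $j(h)=\sum_\pm w(\pm h)a(\pm h)^2-h^2$.
\begin{enumerate}[(a)]
\item We have $0<j(h)\le\sech(h/2)+\frac12$. Also $\Psi_\rho(\omega)/\omega^2\le\frac12\int j\,d\rho$, with equality in the limit $\omega\to0$.
\item For $|\omega|\le1$, $\;|\Psi_\rho(\omega)-\Psi_{\rho'}(\omega)|=O\big(\omega^2\int|u_\rho-u_{\rho'}|\,(1+x^2)^{-1}dx\big)$.
\item For $0\le t\le\frac12$, $\;\sum_\pm w(\pm h)\big(\cosh(ta(\pm h))-1\big)\le\cosh(th)-1+O(t^2)$.
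\end{enumerate}
\end{lemma}

\subsection{The critical parameter}
Let $\rho^\theta_0=0$ and $\rho^\theta_{n+1}=\cR_\theta\rho^\theta_n$, so that $\rho_1^\theta=\theta\delta_0$. These measures increase with $n$ and with $\theta$. By (\ref{eq:lip}) their potentials are $L^1$-continuous in $\theta$. Let $\Phi(y)=y-1-\ln y\ge0$. By (\ref{eq:mass}), any fixed point $\rho$ of $\cR_\theta$ satisfies
\begin{equation}\label{eq:fixed}
F(\rho)=1+\ln\theta+\Phi(|\rho|),\qquad \Phi(\hat\rho(\omega))=\Phi(|\rho|)+\Psi_\rho(\omega).
\end{equation}

\begin{proposition}\label{prop:critical}
There is $\theta_*\in[1/e,1]$ such that $|\rho_n^\theta|\le1$ for all $n$ if $\theta\le\theta_*$, and $|\rho^\theta_n|\to\infty$ if $\theta>\theta_*$. The limit $\rho_*$ of $\rho_n^{\theta_*}$ is a probability measure, it is the unique solution of (\ref{eq:rde}), and $\theta_*=e^{-\gamma_*}$.
\end{proposition}
\begin{proof}
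Every fixed point $\rho$ has mass at most $1$. Otherwise $1<\hat\rho(\omega)\le|\rho|$ for small $\omega$, so $\Phi(\hat\rho(\omega))\le\Phi(|\rho|)$. This contradicts (\ref{eq:fixed}), because $\Psi_\rho(\omega)>0$ for small $\omega\ne0$ by Lemma~\ref{lem:elem}(a).

If the masses $|\rho_n^\theta|$ are bounded, then $\rho^\theta_n$ increases to a fixed point $\rho^\theta$, so they are all at most $1$. The set of such $\theta$ is closed under decreasing $\theta$ and under limits. It contains $1/e$ by (\ref{eq:mass}), and it is bounded by $1$ because $|\rho_1^\theta|=\theta$. So it has the form $(0,\theta_*]$.

Suppose that for some $n$,
\begin{equation}\label{eq:cert}
|\rho^\theta_n|<1\qquad\text{and}\qquad F(\rho_n^\theta)>1+\ln\theta .
\end{equation}
Since $F$ is monotone, (\ref{eq:mass}) gives $|\rho^\theta_{m+1}|\le\exp(|\rho_m^\theta|-1)\le1$ for all $m\ge n$. Thus $\theta\le\theta_*$. As (\ref{eq:cert}) is an open condition on $\theta$, it fails at $\theta_*$ for every $n$. By (\ref{eq:fixed}) it would hold there for large $n$ if $|\rho_*|<1$. Hence $|\rho_*|=1$. Now (\ref{eq:R}) shows that $\rho_*$ solves (\ref{eq:rde}) and that $\theta_*=\exp(-\int\kappa\,d\rho_*)$.

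Let $\rho$ be any solution of (\ref{eq:rde}). It is symmetric, and it is a fixed point of $\cR_\theta$ for $\theta=\exp(-\int\kappa\,d\rho)$. So $\rho^\theta_n\preceq\rho$ for all $n$, and $\theta\le\theta_*$. Apply (\ref{eq:lip}) to the fixed points $\rho$ and $\rho^\theta$. Since $\chi<1$, they are equal. Finally $1=|\rho^\theta|\le|\cR_\theta\rho_*|=\theta/\theta_*$, so $\theta=\theta_*$ and $\rho=\rho_*$.
\end{proof}

This proves Theorem~\ref{th:constant} apart from the numerical bounds, which are in Section~\ref{sec:left}. Write $u_*=u_{\rho_*}$.

\begin{lemma}\label{lem:tail}
We have $1-\hat\rho_*(\omega)=\Theta(|\omega|)$ as $\omega\to0$, and $\int_{|x|>t}u_*=\Theta(1/t)$ as $t\to\infty$.
\end{lemma}
\begin{proof}
The first claim follows from $\Phi(\hat\rho_*)=\Psi_{\rho_*}$, Lemma~\ref{lem:elem}(a), and $\Phi(y)\sim(1-y)^2/2$ as $y\to1$.

Let $Y$ have density $u_*/4$. By (\ref{eq:pot}), $1-\E\cos\omega Y=\Theta(|\omega|)$ as well. The truncation inequality gives
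\[
\Prob[|Y|>t]\le t\int_0^{2/t}(1-\E\cos\omega Y)\,d\omega=O(1/t),
\]
and so $\E\min(Y^2,t^2)=O(t)$. Taking $\omega=\eta/t$, we get
\[
\Omega(\eta/t)\le1-\E\cos\omega Y\le O(\eta^2/t)+2\,\Prob[|Y|>t].
\]
A small constant $\eta$ gives the lower bound.
\end{proof}

\section{Reconstruction}\label{sec:rec}

In this section we relate the coloring process to $\cR_\theta$ and prove Theorem~\ref{th:rec}. Deleting subtrees only discards information, so in Theorems \ref{th:non} and \ref{th:rec} we may take $\Delta$ within $1$ of the stated bound. From now on $k$ is large and
\[
D=\frac{\Delta}{k-1},\qquad R=\ln D\sim\ln\ln k,\qquad \theta=\Delta e^{-D}.
\]
On the scale (\ref{eq:scale}),
\begin{equation}\label{eq:theta}
\ln(\theta/\theta_*)=\gamma_*-\gamma+O(\ln\ln k/\ln k).
\end{equation}
In particular $\frac13\le\theta\le\frac12$, by the bounds in Theorem~\ref{th:constant}.

A {\em channel} is a random probability vector $X$ on $[k]$ whose law is invariant under permutations of $[k]$. We view $X$ as the posterior of a uniformly random color. Expectation given that this color is $1$ is then $\E_1[\,\cdot\,]=\E[kX(1)\,\cdot\,]$.

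Let $\BP X$ be the posterior of the root when its children are observed independently through $X$. Given that the root has color $c$, the observations $X^{(i)}$ are independent, with density $\frac k{k-1}(1-X(c))$ relative to the law of $X$. Thus $\BP X(c)$ is proportional to
\[
Z_c=\prod_i\big(1-X^{(i)}(c)\big),
\]
and $X_{\ell+1}=\BP X_\ell$ in law.

For a channel $X$ put $W_c=X(c)/X(1)$ and $S=\sum_{c\ne1}W_c$. Define
\begin{align*}
\lambda[X]&=\Delta\,\E_1\big[\sqrt{W_2}\,;\ \ln W_2\in\cdot\,\big],\\
V[X](x)&=D\,g(x)\,\E_1\min\big(1,\,W_2+(e^{|x|}-1)S\big).
\end{align*}
Exchanging colors $1$ and $2$ shows that $\lambda[X]\in\cM$. Also
\begin{equation}\label{eq:Glambda}
G_{\lambda[X]}(t)=\Delta\,\E_1\min(1,tW_2).
\end{equation}
In particular $1-u_{\lambda[X]}(0)/\Delta$ is the total variation distance between the laws of $X$ given colors $1$ and $2$.

\begin{lemma}\label{lem:identity}
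For every channel $X$ the function $V=V[X]$ is admissible. On the Poisson tree $\lambda[\BP X]=\theta\,\cE(V)$. On the complete tree $u_{\lambda[\BP X]}=(1+O(k^{-1/4}))\,\theta\,u_{\cE(V)}$, uniformly on $\reals$.
\end{lemma}
\begin{proof}
Let
\[
\beta=\frac{k}{k-1}\,\E\Big[\sqrt{(1-X(1))(1-X(2))}\,;\ \ln\frac{1-X(2)}{1-X(1)}\in\cdot\,\Big]\in\cM .
\]
If the root has $n$ children, then $\lambda[\BP X]=\Delta\beta^{*n}$. For $x\ge0$ and $t=e^x-1$,
\begin{align*}
e^{x/2}u_\beta(x)&=\frac k{k-1}\,\E\min\big(1-X(2),\,e^x(1-X(1))\big)\\
&=1-\frac k{k-1}\,\E\big(1-X(2)-e^x(1-X(1))\big)_+
=1-\frac1{k-1}\,\E_1(1-W_2-tS)_+ .
\end{align*}
Therefore $u_\beta\le g$ and $V=\Delta(u_\beta-g)+Dg$. So $V$ is admissible, and if $\mathsf N$ is Poisson with mean $s\Delta$, then
\[
\E\,\beta^{*\mathsf N}=e^{-sD}\cE(sV).
\]
Taking $s=1$ settles the Poisson tree.

For the complete tree, $u_\beta\le g$ implies that $u_{\beta^{*n}}$ is nonincreasing in $n$. Also $V\ge0$, so $\cE(sV)$ increases with $s$ and $g\le u_{\cE(V)}$. With $s=1-\Delta^{-1/3}$ we get
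\[
\Prob[\mathsf N\le\Delta]\;u_{\beta^{*\Delta}}\le e^{-sD}u_{\cE(V)},
\]
and with $s=1+\Delta^{-1/3}$ we get
\[
e^{-sD}u_{\cE(V)}\le u_{\beta^{*\Delta}}+\Prob[\mathsf N<\Delta]\;u_{\cE(V)} .
\]
In each case $\mathsf N$ falls on the wrong side of $\Delta$ with probability $e^{-\Omega(\Delta^{1/3})}\le e^{-D}/k$. Moreover $|s-1|D=O(k^{-1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rec}]
We first bound one step of the true process. Suppose $\lambda[X]\preceq\rho$ and $|\rho|\le1$. The function $\min(1,\cdot)$ is subadditive, so (\ref{eq:Glambda}) gives
\[
D\,\E_1\min(1,W_2+tS)\le\frac{G_\rho(1)}{k-1}+G_\rho(t).
\]
The left side is also at most $D$. Since $G_\rho(t)\le\sqrt t\le Dt+1/D$, the left side is at most
\[
\min\big(G_\rho(t),\,Dt,\,D\big)+2/D=G_{\rho\wedge D\delta_0}(t)+2/D .
\]
Thus $V[X]\le\cA u_{\rho\wedge D\delta_0}+2g/D$. Define the monotone map $\tilde\cR_\vartheta\rho=\cR_\vartheta(\rho\wedge D\delta_0)$. By Lemmas \ref{lem:compare} and \ref{lem:identity},
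\begin{equation}\label{eq:upper}
\lambda[\BP X]\preceq\tilde\cR_{\vartheta}\rho\qquad\text{whenever }\vartheta\ge\theta e^{3/D}.
\end{equation}

Next we find an invariant set for $\tilde\cR_\vartheta$. We have $|\tilde\cR_\vartheta\rho|=\vartheta\exp(|\rho|-\tilde F(\rho))$, where
\[
\tilde F(\rho)=\tfrac14\int\big(u_\rho-\chi\min(u_\rho,Dg)\big)
\]
is monotone. The iterates of $\tilde\cR_{\theta_*}$ started from $0$ increase to a fixed point $\tilde\rho\preceq\rho_*$. By Lemma~\ref{lem:tail},
\[
\int(u_*-Dg)_+\ge\int_{|x|>4R}u_*-\frac4D=\Omega(1/R).
\]
Hence
\[
|\tilde\rho|\le|\tilde\cR_{\theta_*}\rho_*|=\exp\Big(-\tfrac14\int\chi\,(u_*-Dg)_+\Big)\le1-\Omega(1/R).
\]
Put $\delta=\Phi(|\tilde\rho|)=\Omega(R^{-2})$ and $\vartheta=\theta_*e^\delta$. The fixed point equation gives $\tilde F(\tilde\rho)=1+\ln\vartheta$. So if $\rho\succeq\tilde\rho$ and $|\rho|\le1$, then $\tilde\cR_\vartheta\rho\succeq\tilde\rho$ and $|\tilde\cR_\vartheta\rho|\le e^{|\rho|-1}\le1$.

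By (\ref{eq:theta}), $\theta e^{3/D}\le\vartheta$ if the constant $\alpha$ is small enough. Since $\lambda[X_0]=0$, induction with (\ref{eq:upper}) gives $\lambda[X_\ell]\preceq\tilde\cR_\vartheta^{\,\ell}\tilde\rho$. Hence $u_{\lambda[X_\ell]}(0)\le1$ for all $\ell$, and the total variation distance in the theorem is at least $1-1/\Delta\ge1-1/k$. This distance equals $\frac k2\E|X_\ell(1)-X_\ell(2)|$, so reconstruction holds.
\end{proof}

\section{Non-reconstruction}\label{sec:non}

In this section we prove Theorem~\ref{th:non}. Say that a channel $X'$ {\em refines} $X$ if they can be coupled so that $\E[X'\,|\,X]=X$. An observation through $X$ can then be simulated from one through $X'$ \cite{Blackwell}, so $\BP X'$ refines $\BP X$. As $X_0$ refines every channel, $X_\ell$ refines $X_{\ell+1}$. We measure the noise in a channel by
\[
\Gamma_X(t)=D\,\E_1\min(1,tS)=D\,\E\sum_c\min\big(X(c),\,t(1-X(c))\big).
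\]
By concavity, refining $X$ can only decrease $\Gamma_X$.

The proof has three ingredients. The first is an approximate converse to the union bound of Section~\ref{sec:rec}.

\begin{lemma}\label{lem:lower}
For every channel $X$ there is $\nu[X]\in\cM$ with potential $g(x)\Gamma_X(e^{|x|})$. Let $\nu\preceq\nu[X]$ have mass $m$ and support in $[-b,b]$, where $b\ge1$. Then
\[
u_{\nu[\BP X]}\ge u_{\cR_\theta\nu}-3e^{4m}D^{-1/(8b)}\qquad\text{on }\reals .
\]
If $m\ge1$, then also $u_{\cR_\theta\nu}(0)=\Omega\big(e^{4m/5}/(b\sqrt m)\big)$.
\end{lemma}

The second says that a cutoff at distance $b$ moves the critical parameter by at most $b^{-2+o(1)}$.

\begin{proposition}\label{prop:window}
Let $b$ be large and $\theta\le1$. Suppose that $\nu\in\cM$ has mass at most $3\ln b$ and satisfies $u_\nu\ge u_{\cR_\theta\nu}-b^{-12}$ on $[-b,b]$. Then $\ln(\theta/\theta_*)\le O\big((\ln b)^3/b^2\big)$.
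\end{proposition}

The third is a contraction estimate, proved in Section~\ref{sec:left}.

\begin{lemma}\label{lem:contract}
Let $I(X)=\E(kX(1)-1)^2$. Then $I(\BP X)\le4\big(e^{DI(X)/(k-1)}-1\big)$.
\end{lemma}

We first deduce the theorem from these three statements.

\begin{proof}[Proof of Theorem~\ref{th:non}]
Let $\nu_\ell=\nu[X_\ell]$, which increases with $\ell$, and let $s_\ell=u_{\nu_\ell}(0)$.

{\em Step 1: $s_\ell$ exceeds any given constant.} Put $b=R/(200\ln R)$ and $m=2\ln R$. For masses up to $m$, the error term in Lemma~\ref{lem:lower} is at most $3R^{-17}\le b^{-12}$.

Form $\nu_\ell'$ from $\nu_\ell$ by moving the mass at each $h$ with $|h|>b$ to the nearer of $\pm b$ and multiplying it by $g(|h|-b)$. The potential of $\nu_\ell'$ equals $u_{\nu_\ell}$ on $[-b,b]$ and equals $u_{\nu_\ell}(b)g(|x|-b)$ elsewhere. So $\nu_\ell'\preceq\nu_\ell$, and $\nu'_\ell$ increases with $\ell$.

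Suppose that $|\nu'_\ell|\le m$ for all $\ell$. By Lemma~\ref{lem:lower} and (\ref{eq:lip}), the limit of $\nu_\ell'$ satisfies the hypothesis of Proposition~\ref{prop:window}. Then $\ln(\theta/\theta_*)\le O((\ln R)^5/R^2)$, which contradicts (\ref{eq:theta}) if the constant $C$ is large.

Thus $|\nu'_\ell|>m$ for some $\ell$. Apply Lemma~\ref{lem:lower} to the multiple of $\nu'_\ell$ that has mass $m$. This gives $s_{\ell+1}=\Omega(\sqrt R)$.

{\em Step 2: $s_\ell$ reaches $D^{1/80}$.} If $s_\ell\ge s$, then $s\delta_0\preceq\nu_\ell$ by (\ref{eq:pot}). Use Lemma~\ref{lem:lower} with $b=1$. For a large constant $K$ and $K\le s\le R/40$, it gives
\[
s_{\ell+1}\ge\Omega(e^{4s/5}/\sqrt s)-3D^{-1/40}\ge e^{s/2}\ge s+1 .
\]
So $s_\ell$ eventually reaches $R/40$, and one step later it reaches $D^{1/80}$.

{\em Step 3: contraction.} Let $I_\ell=I(X_\ell)$ and $x_\ell=\E\sum_cX_\ell(c)^2=(I_\ell+1)/k$. Since $\min(z,1-z)\le2z(1-z)$, we have $s_\ell\le2D(1-x_\ell)$. Also $I_\ell/(k-1)\le x_\ell$. So once $s_\ell\ge D^{1/80}$, Lemma~\ref{lem:contract} gives
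\[
I_{\ell+1}\le4e^{Dx_\ell}\le\frac{4\Delta}{\theta}\exp\big(-\tfrac12D^{1/80}\big)=o(k/D).
\]
From then on the exponent in Lemma~\ref{lem:contract} is at most $1$, and each step multiplies $I_\ell$ by at most $8D/(k-1)\le k^{-3/4}$. Since $\E|X_\ell(c)-1/k|\le\sqrt{I_\ell}/k$, the theorem follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:lower}}
Let $\nu\in\cM$ satisfy $G_\nu(\infty)=\int\cosh(h/2)\,\nu(dh)\le D$. Draw $h$ from the measure $\cosh(h/2)\nu(dh)/D$, splitting the remaining probability evenly between $\pm\infty$, and put $q=1/(1+e^{-h})$. Independently, choose distinct colors $c,c'$ uniformly. The {\em pair channel} of $\nu$ is
\[
X^\nu=q\,\mathbf e_c+(1-q)\,\mathbf e_{c'},
\]
where $\mathbf e_c$ is the point mass at $c$. By the symmetry of $\nu$,
\begin{equation}\label{eq:pair}
\Gamma_{X^\nu}(t)=2D\,\E\min(q,t(1-q))=G_\nu(t)\qquad\text{for all }t\ge0 .
\end{equation}

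\begin{lemma}\label{lem:refine}
The measure $\nu[X]$ exists, and $X^\nu$ refines $X$ whenever $\nu\preceq\nu[X]$.
\end{lemma}
\begin{proof}
Let $p=\max(\frac12,\max_cX(c))$. The vector $X$ is a convex combination of vectors $p\,\mathbf e_c+(1-p)\mathbf e_{c'}$ with $c\ne c'$. This is clear if $p>\frac12$. If $p=\frac12$, these vectors are the vertices of the polytope of probability vectors with all entries at most $\frac12$.

Choose the weights in a way that commutes with permutations, and sample one of the vectors. This gives a pair channel $X^{\nu'}$ that refines $X$. For $t\ge1$ both $\Gamma_X(t)$ and $\Gamma_{X^{\nu'}}(t)$ equal $D\,\E\min(1,(1+t)(1-p))$. By (\ref{eq:pair}) we may take $\nu[X]=\nu'$.

Now let $\nu\preceq\nu'$, and let $q,q'$ be the corresponding variables. Both have mean $\frac12$, and $\min(q,t(1-q))=q-(1+t)(q-\frac t{1+t})_+$. So (\ref{eq:pair}) says that $q$ dominates $q'$ in the convex order. By Strassen's theorem \cite{Strassen} they can be coupled with $\E[q\,|\,q']=q'$. Using the same $c,c'$ for both, we see that $X^\nu$ refines $X^{\nu'}$.
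\end{proof}

It therefore suffices to prove Lemma~\ref{lem:lower} for $X=X^\nu$. By (\ref{eq:pair}), $V[X]\ge\cA u_\nu$. Since $u_{\cR_\theta\nu}\le e^m$, Lemmas \ref{lem:compare} and \ref{lem:identity} give
\begin{equation}\label{eq:low1}
u_{\lambda[\BP X]}\ge u_{\cR_\theta\nu}-O(k^{-1/4}e^m).
\end{equation}

Condition on the root having color $1$, and let $W_c=Z_c/Z_1$ and $S$ refer to $\BP X$. Put $z=D^{-1/2}$, and let $M$ be the number of colors $c\ne1$ with $Z_c\ge z$. Considering the cases $M\le1$ and $M\ge2$ shows that
\[
\min(1,tS)\ge\sum_{c\ne1}\min(1,tW_c)\,\mathbf 1\{Z_c\ge z\}-M(M-1).
\]
Take $t=e^{|x|}$, multiply by $Dg(x)$ and take expectations. On the event $Z_c<z$ use $\min(1,tW_c)\le\sqrt{tW_c}$. With $s=1/(4b)$, Markov's inequality yields
\begin{equation}\label{eq:low2}
u_{\nu[\BP X]}\ge u_{\lambda[\BP X]}-\Delta z^s\,\E_1\big[Z_1^{-1/2}Z_2^{1/2-s}\big]-\frac{\Delta^2}{Dz}\,\E_1\big[Z_2^{1/2}Z_3^{1/2}\big].
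\end{equation}

Both expectations are products over the children. On either tree, such an expectation is at most $e^{\Delta(Q-1)}$, where $Q$ is its value for one child. In our two cases
\[
Q=\frac k{k-1}\,\E\prod_i(1-X(i))^{t_i},
\]
with exponents $(\frac12,\frac12-s)$ and $(1,\frac12,\frac12)$ respectively. Let $f_i=1-(1-X(i))^{t_i}\in[0,X(i)]$. We have $\prod_i(1-f_i)\le1-\sum_if_i+\sum_{i<i'}f_if_{i'}$ and $\E X(1)X(2)\le1/(k(k-1))$. Hence
\[
\Delta(Q-1)\le D-\sum_ikD\,\E f_i+\frac{3D}{k-1}.
\]
For the pair channel,
\[
kD\,\E f_i=D-\int\cosh(h/2)\big(q^{t_i}+(1-q)^{t_i}-1\big)\,\nu(dh).
\]
The integrand vanishes if $t_i=1$. Otherwise, by symmetry, assume $q\le\frac12$. Then $\cosh(h/2)\le q^{-1/2}$, so the integrand is at most $q^{-s}\le(1+e^b)^{s}\le2$.

The two expectations in (\ref{eq:low2}) are thus at most $e^{-D+4m+o(1)}$ and $e^{-2D+4m+o(1)}$. Since $\Delta e^{-D}=\theta\le\frac12$, the two error terms are at most $e^{4m}D^{-1/(8b)}$ and $e^{4m}D^{-1/2}$. Together with (\ref{eq:low1}) this proves the first inequality of the lemma.

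For the last claim, (\ref{eq:R}), Lemma~\ref{lem:elem}(a) and $\kappa\ge\frac45$ give
\[
\widehat{\cR_\theta\nu}(\omega)\ge\theta\exp\big(\tfrac45m-2mb^2\omega^2\big).
\]
Insert this in $u_{\cR_\theta\nu}(0)=\frac1{2\pi}\int\widehat{\cR_\theta\nu}(\omega)(\frac14+\omega^2)^{-1}d\omega$, keeping only the range $|\omega|\le1/(b\sqrt m)$. This completes the proof of Lemma~\ref{lem:lower}.

\subsection{Proof of Proposition~\ref{prop:window}}
The idea is that just beyond $\theta_*$ the mass of the iterates passes $1$ before they have spread to distance $b$. Once the mass exceeds $1$, it amplifies any excess in the tails, and this rules out a supersolution. We begin with the time needed to pass $1$.

\begin{lemma}\label{lem:escape}
Let $N$ be large and $\delta\ge0$. If $|\rho_N^{\theta_*e^\delta}|\le1+1/N$, then $\delta=O(\ln N/N^2)$.
\end{lemma}
\begin{proof}
Let $\varepsilon_n=1-|\rho_n^{\theta_*}|$. Since $F(\rho_n^{\theta_*})\le F(\rho_*)=1+\ln\theta_*$, equation (\ref{eq:mass}) gives $\varepsilon_{n+1}\le1-e^{-\varepsilon_n}\le2\varepsilon_n/(2+\varepsilon_n)$. Hence
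\begin{equation}\label{eq:rate}
1-|\rho_n^{\theta_*}|\le2/n .
\end{equation}
So for $N/2\le n\le N$ the iterates at $\theta_*e^\delta$ and at $\theta_*$ both have mass $1+O(1/N)$. There is therefore an $n\in[N/2,N)$ at which both masses grow by only $O(N^{-2})$ in the next step. Let $\rho$ and $\rho'$ be the $n$th iterates at $\theta_*e^\delta$ and at $\theta_*$.

Let $|\omega|\le1$. By (\ref{eq:close}), both $\hat\rho(\omega)$ and $\hat\rho'(\omega)$ equal $\hat\rho_*(\omega)+O(1/N)$, and in particular they are bounded away from $0$. Again by (\ref{eq:close}), each changes by $O(N^{-2})$ in the next step. Since $\Phi(1+O(1/N))=O(N^{-2})$, (\ref{eq:mass}) gives
\begin{equation}\label{eq:approx}
\Phi(\hat\rho)=\Psi_\rho+O(N^{-2}),\qquad \Phi(\hat\rho')=\Psi_{\rho'}+O(N^{-2}).
\end{equation}

Let $d=u_\rho-u_{\rho'}$. By monotonicity $u_\rho\ge e^\delta u_{\rho'}$, so $d\ge\delta\theta_*g$. Consider the kernel
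\[
K(x)=\int_{-1}^1(1-|\omega|)^2e^{i\omega x}\,d\omega=\frac{4(x-\sin x)}{x^3}=\Omega\Big(\frac1{1+x^2}\Big).
\]
For a small constant $\eta\le1$, set $J=\int d(x)K(\eta x)\,dx$. Then $J=\Omega(\delta)$, and Lemma~\ref{lem:elem}(b) gives $|\Psi_\rho-\Psi_{\rho'}|=O(\omega^2J)$. The implied constants do not depend on $\eta$.

By Lemma~\ref{lem:tail}, there is a constant $C_0$ such that $\hat\rho(\omega)$ and $\hat\rho'(\omega)$ are at most $1-\Omega(|\omega|)$ for $C_0/N\le|\omega|\le\eta$. Between these two values $|\Phi'|=\Omega(|\omega|)$. So in this range (\ref{eq:approx}) gives
\[
|\hat\rho(\omega)-\hat\rho'(\omega)|=O\Big(\frac1{N^2|\omega|}+|\omega|J\Big).
\]
For smaller $|\omega|$ the difference is $O(1/N)$. Since $|\hat d|\le4|\hat\rho-\hat\rho'|$, we conclude that
\[
J=\frac1\eta\int_{-\eta}^\eta\Big(1-\frac{|\omega|}\eta\Big)^2\hat d(\omega)\,d\omega=O\Big(\frac{\ln N}{\eta N^2}+\eta J\Big).
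\]
For small enough $\eta$ the last term can be absorbed, and $J=O(\ln N/N^2)$.
\end{proof}

We now prove the proposition. Let $N=\lfloor\alpha_0b/(13\ln b)\rfloor$, where $\alpha_0$ is a small constant fixed in Step~1. Let $\delta=C_1\ln N/N^2$, where $C_1\ge1$ exceeds the constant in Lemma~\ref{lem:escape}. Then $\delta=O((\ln b)^3/b^2)$. Suppose for a contradiction that $\theta\ge\theta_*e^{2\delta}$.

By Lemma~\ref{lem:escape} and continuity, there is $\vartheta\in[\theta_*,\theta_*e^\delta]$ with $|\rho_N^\vartheta|=1+1/N$. Write $\rho_n=\rho_n^\vartheta$.

{\em Step 1: the iterates stay inside the window.} Let $t=\alpha_0/N$ and $\xi_n=\int(\cosh th-1)\,\rho_n(dh)$. Lemma~\ref{lem:formula} gives the L\'evy measure of $\rho_{n+1}$, and so by Lemma~\ref{lem:elem}(c), for $n<N$,
\[
\xi_{n+1}\le(1+1/N)\big(e^{\xi_n+C_2t^2}-1\big)
\]
with an absolute constant $C_2$. As long as $\xi_n+C_2t^2\le1/N$, the right side is at most $(1+1/N)^2(\xi_n+C_2t^2)$. If $\alpha_0$ is small, induction therefore gives $\xi_n\le e^2C_2nt^2$ for all $n\le N$. Consequently, for $n\le N$,
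\begin{equation}\label{eq:spread}
\int h^2\rho_n(dh)=O(N),\qquad \int_{|x|>b}u_{\rho_n}=O(e^{-tb})\le b^{-12}.
\end{equation}

{\em Step 2: $\nu$ nearly dominates the iterates.} Let $\zeta_n=\nu\wedge\rho_n$ and $r_n=\|u_{\rho_n}-u_{\zeta_n}\|_1$, so that $r_0=0$. We have $\cR_\vartheta\zeta_n\preceq\rho_{n+1}$, and by (\ref{eq:lip}) their potentials are at $L^1$ distance at most $(1+1/N)r_n$. On $[-b,b]$ the hypothesis gives $u_\nu\ge u_{\cR_\vartheta\zeta_n}-b^{-12}$. Using (\ref{eq:spread}) outside $[-b,b]$, we get
\[
r_{n+1}\le(1+1/N)r_n+3b^{-11}.
\]
So $r_n\le b^{-10}$ for $n\le N$. Put $\zeta=\zeta_{N-1}$, $\zeta^+=\cR_\vartheta\zeta$ and $d=u_\nu-u_\zeta\ge0$. Then $\|d\|_1\le12\ln b$ and
\begin{equation}\label{eq:zeta}
\|u_{\rho_N}-u_{\zeta^+}\|_1\le2b^{-10}.
\end{equation}
Since $\theta\ge e^\delta\vartheta$, Lemma~\ref{lem:compare} provides $\bar\rho\succeq\zeta^+$ with
\begin{equation}\label{eq:lin}
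u_{\cR_\theta\nu}\ge(1+\delta)u_{\zeta^+}+\bar\rho*\cA d .
\end{equation}

{\em Step 3: a test function.} Let $x_0=20\ln b$ and $\omega=\pi/(b/2-x_0)$. Let $\psi_0(x)=\sin(\omega(|x|-x_0))$ for $x_0\le|x|\le b/2$, and $\psi_0(x)=0$ elsewhere. Put $\psi=g*\psi_0$, so that $0\le\psi\le4$.

For $x\in[x_0,b/2]$ and $|h|\le\pi/\omega$ we have $\psi_0(x+h)\ge\sin(\omega(x+h-x_0))$. So by symmetry and (\ref{eq:spread}),
\begin{align*}
(\rho_N*\psi_0)(x)&\ge\psi_0(x)\int_{|h|\le\pi/\omega}\cos(\omega h)\,\rho_N(dh)\\
&\ge\psi_0(x)\int\Big(1-\frac{\omega^2h^2}2\Big)\rho_N(dh)\ge\psi_0(x)\Big(1+\frac1N-O\Big(\frac N{b^2}\Big)\Big).
\end{align*}
As $N=o(b)$, it follows that $\rho_N*\psi_0\ge\psi_0$ on $\reals$. With (\ref{eq:zeta}) this gives
\[
\bar\rho*\psi=u_{\bar\rho}*\psi_0\ge u_{\zeta^+}*\psi_0\ge u_{\rho_N}*\psi_0-2b^{-10}\ge\psi-2b^{-10}.
\]

The function $\psi$ is itself a potential. So for $x\ge0$, (\ref{eq:pot}) gives $\psi(a(x))\ge\psi(x)/w(x)$ and $\psi(x)\le e^{x/2}\psi(0)\le4e^{x/2}b^{-10}$. Hence by (\ref{eq:adjoint}),
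\[
\cA^*\psi(x)\ge w(x)^{-4}\psi(x)\ge(1-2e^{-x})\psi(x)\ge\psi(x)-8b^{-10}.
\]
Combining the last two displays,
\begin{equation}\label{eq:gain}
\int\psi\cdot(\bar\rho*\cA d)\ge\int\psi\,d-O(b^{-9}).
\end{equation}

{\em Step 4: the contradiction.} We have $u_{\cR_\theta\nu}\le b^3$, $\int\psi\le4b$ and $\int_{|x|>b}\psi=O(be^{-b/4})$. So the hypothesis gives $\int\psi\,u_\nu\ge\int\psi\,u_{\cR_\theta\nu}-O(b^{-11})$. Since $u_\nu=u_\zeta+d\le u_{\rho_N}+d$, inequalities (\ref{eq:zeta}), (\ref{eq:lin}) and (\ref{eq:gain}) yield
\[
\int\psi\,u_{\rho_N}+\int\psi\,d\ \ge\ (1+\delta)\int\psi\,u_{\rho_N}+\int\psi\,d-O(b^{-9}).
\]
That is, $\delta\int\psi\,u_{\rho_N}=O(b^{-9})$.

On the other hand, by Lemma~\ref{lem:tail} there is a constant $C_3$ such that $u_*$ has integral $\Omega(1/x_0)$ over the set $2x_0\le|x|\le C_3x_0$. By (\ref{eq:rate}) the same is true of $u_{\rho_N^{\theta_*}}$, and hence of $u_{\rho_N}$. On this set $\psi=\Omega(x_0/b)$. Thus $\int\psi\,u_{\rho_N}=\Omega(1/b)$, and $\delta=O(b^{-8})$. This contradicts $\delta\ge b^{-2}$ and proves Proposition~\ref{prop:window}.

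\section{Remaining proofs}\label{sec:left}

We now supply the computations postponed above.

\begin{proof}[Proof of Lemma~\ref{lem:elem}]
The expressions involved are even, so let $h\ge0$. Write $a_\pm=a(\pm h)$ and $w_\pm=w(\pm h)$. Then $a_+-h=a_-\le e^{-h}$, $\;0\le w_+-1\le e^{-h}$ and $w_-\le2e^{h/2}$. For any function $f$,
\begin{equation}\label{eq:split}
\sum_\pm w_\pm f(a_\pm)-f(h)=w_-f(a_-)+(w_+-1)f(a_+)+\int_h^{a_+}f'(x)\,dx .
\end{equation}

(a) Taking $f(x)=x^2$ shows that $j>0$. Taking $f(x)=1-\cos\omega x$, so that $|f'(x)|\le\omega^2x$, shows that the integrand of $\Psi_\rho(\omega)$ is at most $\omega^2j(h)/2$ in absolute value. The limit follows by dominated convergence.

For the bound on $j$, let $p=1/(1+e^{-h})$ and $q=1-p$. Then
\[
j(h)=2\ln p\ln q+(p^{-1/2}-1)\ln^2q+(q^{-1/2}-1)\ln^2p .
\]
Using $-\ln q\le p/\sqrt q$ and $-\ln p\le q/\sqrt p$, we get
\[
j(h)\le2\sqrt{pq}+\frac{p^{3/2}}{1+\sqrt p}+\frac{q^{3/2}}{1+\sqrt q}\le\sech(h/2)+\frac12 .
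\]

(b) Let $f(x)=(\frac14+\omega^2)\cos\omega x-\frac14$. By (\ref{eq:pot}), (\ref{eq:mass}) and the definition of $\cR_\theta$,
\[
\Psi_\rho(\omega)=\int f\cdot(u_\rho-\cA u_\rho)=\int u_\rho\cdot(f-\cA^*f).
\]
For $|\omega|\le1$ we have $|f(x)|\le\omega^2(1+x^2)$ and $|f'(x)|\le2\omega^2|x|$. Hence
\[
|f(h)-\cA^*f(h)|\le|f(h)-f(a_+)|+(1-w_+^{-3})|f(a_+)|+w_-^{-3}|f(a_-)|=O\big(\omega^2(1+h^2)e^{-h}\big).
\]

(c) Apply (\ref{eq:split}) to $f(x)=\cosh tx-1$. For $x\ge0$ we have $f(x)\le t^2x^2e^{x/2}$ and $f'(x)\le t^2xe^{x/2}$. So each of the three terms is $O(t^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Let $\E'$ refer to the law under which the number of children is as before, but the $X^{(i)}$ are independent copies of $X$. Relative to this law, the observations given root color $c$ have density
\[
Y_c=\prod_i\Big(1-\frac{kX^{(i)}(c)-1}{k-1}\Big).
\]
Let $\bar Y=\frac1k\sum_cY_c$ and $U=\frac1k\sum_c(Y_c-\bar Y)^2$. Then $I(\BP X)=\E'[U/\bar Y;\,\bar Y>0]$.

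We have $U\le k\bar Y^2$. Considering $\bar Y\ge\frac12$ and $\bar Y<\frac12$ separately gives
\[
U/\bar Y\le2U+2k(\bar Y-1)^2 .
\]
The variables $kX(c)-1$ have mean $0$ and variance $I(X)$, and they sum to $0$. So their covariances are $-I(X)/(k-1)\in[-1,0]$. It follows that
\[
\E'(Y_1-1)^2\le e^{DI(X)/(k-1)}-1\qquad\text{and}\qquad\E'(Y_1-1)(Y_2-1)\le0 .
\]
Hence both $\E'U$ and $k\,\E'(\bar Y-1)^2$ are at most $\E'(Y_1-1)^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of the bounds in Theorem~\ref{th:constant}]
The lower bound holds because $\kappa\ge2\sqrt2-2>0.828$.

For the upper bound, let $y(\omega)=\hat\rho_*(\omega)\in(0,1]$, and put
\[
m=\E\sech(H/2)=\int y(\omega)\sech(\pi\omega)\,d\omega .
\]
Here $\sech(\pi\omega)$ is a probability density, and $\int|\omega|\sech(\pi\omega)\,d\omega=4\mathsf G/\pi^2<0.3713$, where $\mathsf G$ is Catalan's constant. By (\ref{eq:fixed}) and Lemma~\ref{lem:elem}(a),
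\[
\sqrt{2\Phi(y(\omega))}\le|\omega|\sqrt{m+1/2}.
\]
On $(0,1]$ we have $2\Phi(y)=\sum_{n\ge2}2(1-y)^n/n$. So $\sqrt{2\Phi}$ is the Euclidean norm of a sequence of nonnegative convex functions, and is convex. Jensen's inequality now gives
\[
2\Phi(m)\le0.138\,(m+\tfrac12).
\]
This fails for $m\le0.65$, since then the left side exceeds $0.161$ and the right side is less than $0.159$. Thus $m>0.65$.

Finally, with $z=\sech(h/2)$ we have $1-\kappa(h)=z/(1+\sqrt{1+z})^2\ge(3-2\sqrt2)z$. Therefore $\gamma_*\le1-0.65\,(3-2\sqrt2)<0.889$.
\end{proof}

\end{document}
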